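\documentclass{amsart}

\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{amsmath}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{observation}[proposition]{Observation}
\theoremstyle{definition}
\newtheorem{example}[proposition]{Example}
\newtheorem{definition}[proposition]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}

\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Imag}{Im}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\Hess}{Hess}
\newcommand{\Cb}{\mathbb{C}}
\newcommand{\Rb}{\mathbb{R}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Wc}{\mathcal{W}}
\newcommand{\dbar}{\bar{\partial}}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\norm}[1]{\left\|#1\right\|}

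\begin{document}

\title{Global regularity from $\Cb$-convexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the $\dbar$-Neumann operators and the Bergman projections of a smoothly bounded $\Cb$-convex domain are bounded on every Sobolev space $W^s$, $s \geq 0$. No assumption is made on the type of the boundary or on the analytic disks it contains. The same holds for any smoothly bounded pseudoconvex domain which has a holomorphic support function near its points of infinite type, and all these domains have Diederich-Forn{\ae}ss index one. The proof rescales the domain along the sets where a supporting hypersurface touches the boundary, shows that the limits are not twisted, and uses this to build bounded weights with large Hessians. We also show that convexity in local holomorphic coordinates is not enough for global regularity.
\end{abstract}

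\maketitle

\tableofcontents

\section{Introduction}

Let $\Omega \subset \Cb^d$, $d \geq 2$, be a bounded pseudoconvex domain with $C^\infty$ boundary. Write $N_q$ for its $\dbar$-Neumann operator on $(0,q)$-forms and $P_q$ for the Bergman projection, that is, the orthogonal projection of $L^2_{(0,q)}(\Omega)$ onto $\ker \dbar$. We call $\Omega$ \emph{exactly regular} if for each $s \geq 0$ there is a constant $C_s$ such that
\begin{align*}
\norm{N_q u}_s \leq C_s \norm{u}_s \quad (1 \leq q \leq d) \qquad \text{and} \qquad \norm{P_q u}_s \leq C_s \norm{u}_s \quad (0 \leq q \leq d)
\end{align*}
for all $(0,q)$-forms $u$ with coefficients in the $L^2$-Sobolev space $W^s(\Omega)$. Exact regularity implies \emph{global regularity}: these operators preserve smoothness up to the boundary. For $P_0$ the latter property is known as Condition R.

Catlin~\cite{C1984,C1987} proved that domains of finite type are exactly regular. Boas-Straube~\cite{BS1991} proved the same for domains having a defining function which is plurisubharmonic on the boundary, and hence for all smoothly bounded convex domains. On the other hand, the worm domains of Diederich-Forn{\ae}ss~\cite{DF1977b} are not exactly regular, by Barrett~\cite{B1992}, and not even globally regular, by Christ~\cite{Ch1996}. It is a central problem in the subject to decide which domains are regular; see the book~\cite{S2010} for an account.

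This paper solves that problem for $\Cb$-convex domains. A domain is \emph{$\Cb$-convex} if each non-empty intersection with a complex affine line is connected and simply connected. For a smoothly bounded domain this is equivalent to lineal convexity, which asks that the complex tangent hyperplanes of $\partial \Omega$ do not meet $\Omega$~\cite{APS2004}.

The regularity results we know of for this class all exclude analytic disks from the boundary. In the finite type case Catlin's theorem applies, and Sarkar~\cite{Sa2026} has recently related finite type, Gromov hyperbolicity, and subelliptic estimates on these domains. When the boundary contains no analytic disks, Zimmer~\cite{Z2021} showed that $N_1$ is compact, which implies exact regularity. He also showed that compactness fails once a disk is present. Our first result has no such restriction.

\begin{theorem}\label{thm:main} Suppose $\Omega \subset \Cb^d$ is a bounded $\Cb$-convex domain with $C^\infty$ boundary. Then $\Omega$ is exactly regular.
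\end{theorem}

\begin{remark} On a convex domain the real tangent hyperplane is constant along each analytic disk in the boundary. On a $\Cb$-convex domain only the complex tangent hyperplane is constant, and the real one can rotate around it. Rotation of this kind is what makes the worm domains irregular, so it has to be controlled in the proof.
\end{remark}

We deduce Theorem~\ref{thm:main} from a statement in which hyperplanes are replaced by complex hypersurfaces.

\begin{definition}\label{defn:support} Suppose $\Omega \subset \Cb^d$ is a smoothly bounded domain and $S \subset \partial \Omega$ is relatively open. A \emph{holomorphic support function on $S$} is a $C^\infty$ function $\Phi : S \times U \rightarrow \Cb$, where $U$ is a neighborhood of $\overline{\Omega}$, such that for every $\zeta \in S$:
\begin{enumerate}
\item $\Phi(\zeta,\cdot)$ is holomorphic and $\Phi(\zeta,\zeta)=0$,
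\item $\Phi(\zeta,\cdot)$ has no zeros in $\Omega$, and
\item the differential of $\Phi(\zeta,\cdot)$ is non-zero at each of its zeros in $\partial \Omega$.
\end{enumerate}
\end{definition}

Functions of this kind are the denominators in Cauchy-Fantappi\`e integral formulas~\cite{R1986}. The definition asks for no lower bound on $\abs{\Phi}$, and the hypersurface $\{\Phi(\zeta,\cdot)=0\}$ may touch $\partial\Omega$ in a large set.

\begin{theorem}\label{thm:support}(see Section~\ref{sec:pf_support}) Suppose $\Omega \subset \Cb^d$ is a bounded pseudoconvex domain with $C^\infty$ boundary. If there is a holomorphic support function on an open subset of $\partial \Omega$ containing all points of infinite type, then $\Omega$ is exactly regular.
\end{theorem}

The method resembles Zimmer's proof of subelliptic estimates on convex domains with Gromov hyperbolic Kobayashi metric~\cite{Z2022}. There the domain is rescaled at each boundary point, and compactness of the resulting family gives uniform constants. Local plurisubharmonic functions are built from supporting hyperplanes and then assembled into bounded weights with large Hessians. In that argument the thing to be excluded is an analytic disk in the boundary of a blow-up. Here disks are allowed, and the thing to be excluded is a twist in the blow-up. Section~\ref{sec:outline} describes the proof and its sources.

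Our second main result concerns the \emph{Diederich-Forn{\ae}ss index} of $\Omega$. This is the supremum of the $\eta \in (0,1)$ for which some smooth defining function $r$ makes $-(-r)^\eta$ strictly plurisubharmonic on $\Omega$. It is always positive~\cite{DF1977a}, and Forn{\ae}ss-Herbig~\cite{FH2008} showed that it equals one under the hypothesis of~\cite{BS1991}. Its connection with regularity has been studied by Kohn~\cite{K1999}, Harrington~\cite{H2011}, and Liu-Straube~\cite{LS2022}.

\begin{theorem}\label{thm:DF}(see Section~\ref{sec:pf_DF}) Suppose $\Omega$ is as in Theorem~\ref{thm:main} or Theorem~\ref{thm:support}. Then there exists $C > 1$ with the following property: for every $\eta \in (0,1)$ there is a smooth defining function $r$ such that $-(-r)^\eta$ is strictly plurisubharmonic on $\Omega$ and $C^{-1} \leq \norm{\nabla r} \leq C$ on $\partial \Omega$. In particular, $\Omega$ has Diederich-Forn{\ae}ss index one.
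\end{theorem}

By theorems of Bell~\cite{Be1981}, Bell-Catlin~\cite{BC1982}, and Diederich-Forn{\ae}ss~\cite{DF1982}, Condition R on the source domain has the following consequence.

\begin{corollary} Suppose $\Omega_1, \Omega_2 \subset \Cb^d$ are bounded pseudoconvex domains with $C^\infty$ boundary. Assume $\Omega_1$ is $\Cb$-convex or, more generally, satisfies the hypothesis of Theorem~\ref{thm:support}. Then every proper holomorphic map $\Omega_1 \rightarrow \Omega_2$ extends smoothly to $\overline{\Omega}_1$, and every biholomorphism extends to a diffeomorphism of the closures.
\end{corollary}

It matters that the hypersurfaces in Definition~\ref{defn:support} are defined globally. The corresponding local statement is false, even under a much stronger local assumption.

\begin{example}\label{ex:worm}(see Section~\ref{sec:worm}) There is a bounded pseudoconvex domain $\Wc \subset \Cb^2$ with $C^\infty$ boundary such that:
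\begin{enumerate}
\item near each boundary point there are holomorphic coordinates in which $\Wc$ has a convex defining function, and
\item $\Wc$ is not globally regular.
\end{enumerate}
\end{example}

\subsection{Outline of Paper} There are four parts.
\begin{enumerate}
\item Sections~\ref{sec:background} and~\ref{sec:admissible} state the results we quote and introduce the inequality that our weights will satisfy.
\item Sections~\ref{sec:outline} through~\ref{sec:global} construct the weights.
\item Sections~\ref{sec:pf_support} and~\ref{sec:pf_DF} derive Theorems~\ref{thm:main}, \ref{thm:support}, and~\ref{thm:DF}.
\item Section~\ref{sec:examples} contains examples.
\end{enumerate}

\part{Preliminaries}

\section{Background material}\label{sec:background}

\subsection{Notation} Until Section~\ref{sec:examples}, $\Omega \subset \Cb^d$ is a bounded pseudoconvex domain with $C^\infty$ boundary. We fix a smooth defining function $\rho : \Cb^d \rightarrow \Rb$, so that $\Omega = \{\rho<0\}$ and $d\rho \neq 0$ on $\partial \Omega$.

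\begin{enumerate}
\item For a smooth function $f$ and $v,v' \in \Cb^d$ we write
\begin{align*}
\partial f(v) = \sum_j \frac{\partial f}{\partial z_j} v_j, \qquad \Lc_f(v,v') = \sum_{j,k} \frac{\partial^2 f}{\partial z_j \partial \bar{z}_k} v_j \overline{v'_k}, \qquad \Lc_f(v) = \Lc_f(v,v).
\end{align*}
\item For $\xi \in \partial \Omega$, the \emph{null space of the Levi form} is
\begin{align*}
\Nc_\xi = \{ v \in \Cb^d : \partial \rho(v) = 0 \text{ and } \Lc_\rho(v) = 0 \text{ at } \xi\}.
\end{align*}
Its elements are called null vectors. The pairs $(\xi,v)$ with $v \in \Nc_\xi$ and $\norm{v}=1$ form a compact set.
\item If $u$ is a $(0,q)$-form and $J$ is an increasing multi-index of length $q-1$, then $u^J = (u_{1J}, \dots, u_{dJ})$. A primed sum runs over all such $J$.
\end{enumerate}

\subsection{Points of finite type} Let $\Sigma \subset \partial \Omega$ be the set of points of infinite type in the sense of D'Angelo. This set is compact~\cite{DA1982}. Away from $\Sigma$ we use the following theorem, which is not needed for Theorem~\ref{thm:main}.

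\begin{theorem}[Catlin~\cite{C1984,C1987}]\label{thm:catlin} Suppose $\zeta \in \partial \Omega \setminus \Sigma$. Then $\zeta$ has a neighborhood $W_0$ in $\partial \Omega$ with the following property: for every $\Lambda > 0$ there is a smooth function $\lambda$, defined near $W_0$, such that $0 \leq \lambda \leq 1$ and $\Lc_\lambda(v) \geq \Lambda \norm{v}^2$ at all points of $W_0$ and for all $v \in \Cb^d$.
\end{theorem}

\subsection{A criterion for exact regularity}

\begin{theorem}[{Straube~\cite[Theorem 1]{S2008}}]\label{thm:straube} Let $1 \leq q \leq d$. Suppose there exists $C>1$ with the following property: for every $\epsilon > 0$ there are a smooth defining function $r$ and a constant $C_\epsilon$ such that $C^{-1} < \norm{\nabla r} < C$ on $\partial \Omega$ and
\begin{align}\label{eq:straube}
\sideset{}{'}\sum_J \int_\Omega \Big| \sum_{j,k} \frac{\partial^2 r}{\partial z_j \partial \bar{z}_k} \frac{\partial \rho}{\partial \bar{z}_j} \overline{u_{kJ}} \Big|^2 \leq \epsilon \left( \|\dbar u\|_0^2 + \|\dbar^* u\|_0^2 \right) + C_\epsilon \norm{u}_{-1}^2
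\end{align}
for all $u \in C^\infty_{(0,q)}(\overline{\Omega}) \cap \dom(\dbar^*)$. Then $N_q$ is bounded on $W^s_{(0,q)}(\Omega)$ for every $s \geq 0$.
\end{theorem}

By Boas-Straube~\cite{BS1990}, if $N_1,\dots,N_d$ are bounded on every $W^s$, then so are $P_0,\dots,P_d$. So exact regularity follows once the hypothesis of Theorem~\ref{thm:straube} is verified for each $q$.

\section{Admissible functions}\label{sec:admissible}

In this section we attach two numbers to a defining function and a null vector. The first is D'Angelo's form, whose role in global regularity was found by Boas-Straube~\cite{BS1993}. The second, and the inequality in Definition~\ref{defn:admissible}, appear in the work of Liu~\cite{L2019} and Adachi-Yum~\cite{AY2021} on the Diederich-Forn{\ae}ss index. We prove the properties we need.

Let $r$ be a smooth defining function of $\Omega$ near $\xi \in \partial \Omega$ and let $v \in \Nc_\xi$. Since the Levi form is positive semi-definite, $\Lc_r(v,v')=0$ whenever $\partial r(v')=0$. So there is a unique $\alpha_r(v) \in \Cb$ with
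\begin{align*}
\Lc_r(v,v') = \alpha_r(v) \overline{\partial r(v')} \quad \text{for all } v' \in \Cb^d.
\end{align*}

Next let $L$ be a smooth $\Cb^d$-valued function near $\xi$ with $L(\xi)=v$ and $\partial r(L) \equiv 0$. The function $\Lc_r(L)$ is non-negative on $\partial \Omega$ and vanishes at $\xi$. So its differential at $\xi$ is a multiple of $dr$, and there is a unique $\theta_r(v) \in \Rb$ with
\begin{align}\label{eq:theta}
\Lc_r(L) = -\theta_r(v)\, r + O(\norm{z-\xi}^2).
\end{align}
This number does not depend on $L$. Indeed, let $L_1,\dots,L_{d-1}$ be a local frame of $\ker \partial r$. Any other choice has the form $L+\sum f_j L_j$ with $f_j(\xi)=0$, and each $\Lc_r(L,L_j)$ also vanishes at $\xi$. Finally, define
\begin{align*}
\beta_r(v) = \theta_r(v) - \abs{\alpha_r(v)}^2.
\end{align*}

These numbers do not depend on the choice of holomorphic coordinates. Taking $L$ with constant coefficients in a local frame shows that they are continuous in $(\xi,v)$. In particular, there exists $B>0$ such that
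\begin{align}\label{eq:B}
\abs{\alpha_\rho(v)}^2 + \abs{\beta_\rho(v)} \leq B \norm{v}^2
\end{align}
for all null vectors $v$.

\begin{lemma}\label{lem:change} If $h$ is smooth and real valued near $\xi$ and $v \in \Nc_\xi$, then
\begin{align*}
\alpha_{e^h r}(v) = \alpha_r(v) + \partial h(v) \quad \text{and} \quad \beta_{e^h r}(v) = \beta_r(v) - \Lc_h(v).
\end{align*}
Further, $\partial h(v)$ and $\Lc_h(v)$ depend only on the restriction of $h$ to $\partial \Omega$.
\end{lemma}

\begin{proof} For any vectors $X,Y$ we have
\begin{align*}
e^{-h}\Lc_{e^h r}(X,Y) ={}& \Lc_r(X,Y) + \partial h(X) \overline{\partial r(Y)} + \partial r(X) \overline{\partial h(Y)} \\
& + r \left( \Lc_h(X,Y) + \partial h(X) \overline{\partial h(Y)} \right).
\end{align*}
Setting $X=v$ at $\xi$ gives the first formula.

For the second, choose a smooth field $\nu$ with $\partial r(\nu) \equiv 1$ and let
\begin{align*}
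L' = L - \frac{r\, \partial h(L)}{1+r\,\partial h(\nu)}\, \nu.
\end{align*}
Then $L'(\xi)=v$ and $\partial(e^h r)(L') \equiv 0$. Up to $O(\norm{z-\xi}^2)$,
\begin{align*}
e^{-h}\Lc_{e^h r}(L') = \Lc_r(L) - 2r \Real\left( \alpha_r(v) \overline{\partial h(v)} \right) - 2r\abs{\partial h(v)}^2 + r\left( \Lc_h(v) + \abs{\partial h(v)}^2 \right).
\end{align*}
So $\theta_{e^h r}(v) = \theta_r(v) + \abs{\alpha_r(v)+\partial h(v)}^2 - \abs{\alpha_r(v)}^2 - \Lc_h(v)$, which is the second formula.

If $h$ vanishes on $\partial \Omega$, then $h = g\rho$ with $g$ smooth. So $\partial h(v) = g\,\partial\rho(v)= 0$ and $\Lc_h(v) = g \Lc_\rho(v) = 0$. This proves the last assertion.
\end{proof}

\begin{definition}\label{defn:admissible} Let $M \geq 1$. A smooth real valued function $h$ defined near $\xi \in \partial \Omega$ is \emph{$M$-admissible at $\xi$} if
\begin{align*}
\beta_\rho(v) - \Lc_h(v) > M \abs{\alpha_\rho(v) + \partial h(v)}^2
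\end{align*}
for all non-zero $v \in \Nc_\xi$. Equivalently, $\beta_r(v) > M\abs{\alpha_r(v)}^2$ where $r = e^h\rho$.
\end{definition}

By Lemma~\ref{lem:change} this is a property of $h|_{\partial \Omega}$. Since the unit null vectors form a compact set, the points at which $h$ is $M$-admissible form an open subset of $\partial \Omega$.

\begin{observation}\label{obs:barrier} If $V$ is smooth and positive and $b = \frac{1}{2M}\log V$, then
\begin{align}\label{eq:logV}
-\Lc_b(v) = 2M\abs{\partial b(v)}^2 - \frac{\Lc_V(v)}{2MV}.
\end{align}
In particular, if $V$ is pluriharmonic and $h$ is $2M$-admissible at $\xi$, then $h+b$ is $M$-admissible at $\xi$.
\end{observation}

\begin{proof} The formula is the chain rule. The second statement then follows from $\abs{x+y}^2 \leq 2\abs{x}^2+2\abs{y}^2$. \end{proof}

\part{Bounded weights}

\section{Prior work and outline of the proof of Theorem~\ref{thm:support}}\label{sec:outline}

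In this part we assume that $\Phi$ is a holomorphic support function on an open set $S \supset \Sigma$. We will prove the following.

\begin{theorem}\label{thm:weights} There exists $A > 0$ with the following property: for every $M \geq 1$ there is a function $h \in C^\infty(\partial \Omega)$ which satisfies $\abs{h} \leq A$ and is $M$-admissible at every point of $\partial \Omega$.
\end{theorem}

The essential point is that $A$ does not depend on $M$.

Here is the idea. Suppose a complex hypersurface touches $\partial\Omega$ along a set $K$. If we dilate the direction transverse to the hypersurface, the domain converges to a bundle of half-planes over $K$. For the worm, with $K$ an annulus, this limit was analyzed by Kiselman~\cite{Ki1991} and Barrett~\cite{B1992}. It is twisted, in the sense that no non-zero holomorphic section stays in the boundary lines of the half-planes. When there is a support function, we can move the hypersurface in two opposite directions without entering $\Omega$. In the limit this produces such a section, and the section determines a defining function with $\alpha=\beta=0$ along $K$.

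The order of the steps resembles that in~\cite[Part 3]{Z2022}.
\begin{enumerate}
\item In Section~\ref{sec:blowups} we study the blow-ups and obtain normalized defining functions, with a bound that is uniform by compactness.
\item In Section~\ref{sec:local} we construct a local weight for each boundary point.
\item In Section~\ref{sec:global} we assemble the local weights.
\end{enumerate}
The last step differs from the one in~\cite{Z2022}. There the local functions are added, and a doubling property bounds their overlap. We have no bound on the overlap, so we take a regularized minimum. This use of barriers is in the spirit of Sibony's work on $B$-regular sets~\cite{Si1987}.

\section{Blow-ups along contact sets}\label{sec:blowups}

For $\zeta \in S$ define the \emph{contact set}
\begin{align*}
K_\zeta = \{ y \in \partial \Omega : \Phi(\zeta,y) = 0\}.
\end{align*}
Near $y \in K_\zeta$ the zero set of $\Phi(\zeta,\cdot)$ is a smooth complex hypersurface, and the restriction of $\rho$ to it has a minimum at $y$. So
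\begin{align*}
\partial_z \Phi(\zeta,y) = \mu(\zeta,y)\, \partial \rho(y)
\end{align*}
for some non-zero number $\mu(\zeta,y)$, which depends continuously on $(\zeta,y)$.

Fix a smooth map $T : \partial \Omega \rightarrow \Cb^d$ with $\partial \rho(T) \equiv i$. Viewed as a real vector field, $T$ is tangent to $\partial \Omega$. Let $\zeta_t$ be its integral curve with $\zeta_0 = \zeta$ and define
\begin{align*}
\ell_\zeta(z) = \left.\frac{d}{dt}\right|_{t=0} \Phi(\zeta_t,z).
\end{align*}
This function is holomorphic in $z \in U$ and smooth in $(\zeta,z)$. Finally, let
\begin{align*}
c_\zeta(y) = \frac{i\,\ell_\zeta(y)}{\mu(\zeta,y)} \quad \text{for } y \in K_\zeta, \qquad \text{and} \qquad K_\zeta^* = \{ y \in K_\zeta : \ell_\zeta(y) \neq 0\}.
\end{align*}

Fix a compact set $\Sigma'$ with $\Sigma \subset \Sigma' \subset S$. When $S = \partial \Omega$ we take $\Sigma' = \partial\Omega$.

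\begin{observation}\label{obs:uniform} There exists $A_0 \geq 0$ such that: if $\zeta \in \Sigma'$, then $c_\zeta(\zeta) = 1$ and $\abs{c_\zeta} \leq e^{A_0}$ on $K_\zeta$.
\end{observation}

\begin{proof} Differentiating $\Phi(\zeta_t,\zeta_t)=0$ gives $\ell_\zeta(\zeta) = -i\mu(\zeta,\zeta)$, so $c_\zeta(\zeta)=1$. The bound holds because $c_\zeta(y)$ is continuous on the compact set $\{(\zeta,y) : \zeta \in \Sigma',\ y \in K_\zeta\}$. \end{proof}

For the remainder of the section we fix $\zeta \in \Sigma'$ and drop it from the notation. In particular $\Phi$ now means $\Phi(\zeta,\cdot)$.

\begin{proposition}\label{prop:flat} There exist an open neighborhood $O \subset \{\ell \neq 0\}$ of $K^*$, a holomorphic function $w$ on $O$, and a smooth real valued function $h_0$ on $O$ such that:
\begin{enumerate}
\item $\abs{w} = \abs{\Phi/\ell}$ on $O$, and $\Real w \geq -\abs{w}/2$ on $O \cap \partial \Omega$,
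\item $h_0 = -\log \abs{c}$ on $K^*$,
\item $\partial h_0(v) = -\alpha_\rho(v)$ and $\Lc_{h_0}(v) = \beta_\rho(v)$ for all $y \in K^*$ and $v \in \Nc_y$.
\end{enumerate}
\end{proposition}

The proof needs two lemmas. On $\{\ell \neq 0\}$ define
\begin{align*}
u = -i\,\Phi/\ell.
\end{align*}
At points of $K^*$ we have $u=0$ and
\begin{align}\label{eq:c_du}
\partial \rho = c\, du.
\end{align}
So for $y \in K^*$ we can complete $u$ to holomorphic coordinates $(u,x) \in \Cb \times \Cb^{d-1}$ centered at $y$. By Taylor's formula in $t$,
\begin{align*}
\Phi(\zeta_t,\cdot)/\ell = iu + t + t^2 E(t,u,x)
\end{align*}
with $E$ smooth. By the implicit function theorem, for small $t$ the zero set of $\Phi(\zeta_t,\cdot)$ near $y$ is a graph $u = g(t,x)$. This graph does not meet $\Omega$. So, uniformly for $x$ near $0$,
\begin{align}\label{eq:graphs}
g(t,x) = it + O(t^2) \quad \text{and} \quad \rho(g(t,x),x) \geq 0.
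\end{align}

\begin{lemma}\label{lem:real} The function $c$ is real valued on $K^*$. \end{lemma}

\begin{proof} Fix $y \in K^*$ and coordinates as above. For $t>0$ apply the dilation $(u,x) \mapsto (u/t,x)$. The image of $\Omega$ is defined by $t^{-1}\rho(tu,x)$. On the fiber $x=0$, Equation~\eqref{eq:c_du} shows that these functions converge locally uniformly to $2\Real(c(y)u)$ as $t \searrow 0$. So the fiber of the blow-up over $y$ is the half-plane $\{\Real(c(y)u)<0\}$.

By Equation~\eqref{eq:graphs}, the images of the graphs $u = g(\pm t,x)$ converge to the hyperplanes $u = \pm i$, and the defining functions are non-negative on these images. Hence $\Real(\pm i\, c(y)) \geq 0$ for both signs, and so $c(y) \in \Rb$.
\end{proof}

The sets $K^+ = \{ y \in K^*: c(y)>0\}$ and $K^- = \{ y \in K^* : c(y)<0\}$ are disjoint and relatively closed in $\{\ell \neq 0\}$. Choose disjoint open neighborhoods $O^\pm \subset \{\ell \neq 0\}$ of them and define $w = \mp u$ on $O^\pm$. Then
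\begin{align}\label{eq:c_dw}
\partial \rho = -\abs{c} dw \quad \text{at all points of } K^*.
\end{align}

\begin{lemma}\label{lem:normal_form} Each $y \in K^*$ has a neighborhood $O_y \subset O^+ \cup O^-$, and a defining function $r$ of $\Omega$ on $O_y$, such that:
\begin{enumerate}
\item $\Real w \geq -\abs{w}/2$ on $O_y \cap \partial \Omega$,
\item $r/\rho = 1/\abs{c}$ on $O_y \cap K^*$,
\item $\alpha_r(v) = \beta_r(v) = 0$ for all $y' \in O_y \cap K^*$ and $v \in \Nc_{y'}$.
\end{enumerate}
\end{lemma}

\begin{proof} Use the coordinates $(w,x)$. By Equation~\eqref{eq:c_dw} and the implicit function theorem, near $y$ the domain has a defining function of the form
\begin{align*}
r = -2\Real w + \varphi(\Imag w, x).
\end{align*}
Equation~\eqref{eq:c_dw} also shows that $\varphi$ and $d\varphi$ vanish at every point $y' = (0,x')$ of $K^*$ in the chart. So $\partial r = -dw$ at these points, which gives (2).

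On the graphs in Equation~\eqref{eq:graphs} we have $r \geq 0$, $\Real w = O(t^2)$, and $\Imag w = \mp t + O(t^2)$. Since $\varphi$ is Lipschitz, after shrinking the chart there is a constant $C$ with
\begin{align}\label{eq:phi_lower}
\varphi(t,x) \geq -Ct^2.
\end{align}
On $\partial \Omega$ this says that $2\Real w \geq -C\abs{w}^2$. Shrinking the chart again gives (1).

To prove (3) we blow up a second time. Fix $y' = (0,x') \in K^*$ in the chart and let
\begin{align*}
Q(t,X) = \lim_{\epsilon \searrow 0} \epsilon^{-2} \varphi(\epsilon t, x' + \epsilon X).
\end{align*}
This is a real quadratic form on $\Rb \times \Cb^{d-1}$, and $Q + Ct^2$ is positive semi-definite by Equation~\eqref{eq:phi_lower}. A vector $v \in \Nc_{y'}$ has the form $v = (0,X)$ and satisfies
\begin{align*}
0 = \Lc_r(v) = \tfrac{1}{2}\big( Q(0,X) + Q(0,iX) \big).
\end{align*}
Both terms are non-negative, so both vanish. Hence $(0,X)$ and $(0,iX)$ lie in the kernel of $Q+Ct^2$. Pairing them with $(1,0)$ gives $\sum_j \frac{\partial^2 \varphi}{\partial t \partial x_j}(0,x') X_j = 0$. Therefore
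\begin{align*}
\Lc_r\left(v, \frac{\partial}{\partial w}\right) = \frac{i}{2} \sum_j \frac{\partial^2 \varphi}{\partial t \partial x_j}(0,x') X_j = 0,
\end{align*}
that is, $\alpha_r(v)=0$.

Finally, extend $v$ to the field
\begin{align*}
L = \sum_j X_j \left( \frac{\partial}{\partial x_j} - \frac{\partial r/\partial x_j}{\partial r/\partial w}\, \frac{\partial}{\partial w} \right).
\end{align*}
Then $\partial r(L) \equiv 0$, and $\Lc_r(L)$ does not depend on $\Real w$. Differentiating Equation~\eqref{eq:theta} with respect to $\Real w$ gives $\theta_r(v)=0$. So $\beta_r(v)=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:flat}] Let $O$ be the union of the sets $O_y$. Then (1) holds. Take a locally finite partition of unity $\{\chi_j\}$ on $O$ subordinate to these sets, let $r_j$ be the corresponding defining functions, and put
\begin{align*}
h_0 = \sum_j \chi_j h_j, \quad \text{where } h_j = \log(r_j/\rho).
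\end{align*}
Suppose $y \in K^*$ lies in the support of $\chi_j$ and $v \in \Nc_y$. By Lemmas~\ref{lem:normal_form} and~\ref{lem:change},
\begin{align*}
h_j(y) = -\log\abs{c(y)}, \qquad \partial h_j(v) = -\alpha_\rho(v), \qquad \Lc_{h_j}(v) = \beta_\rho(v).
\end{align*}
None of these values depends on $j$. Since $\sum \chi_j \equiv 1$, the terms of $\partial h_0(v)$ and $\Lc_{h_0}(v)$ which contain derivatives of the $\chi_j$ cancel. This gives (2) and (3).
\end{proof}

\section{Local weights}\label{sec:local}

In this section we construct, for each boundary point, an admissible function which is small at that point and large at the edge of its domain.

\begin{proposition}\label{prop:local} Suppose $M \geq 1$ and $\zeta \in \partial \Omega$. Then there exist a relatively open set $W \subset \partial \Omega$ containing $\zeta$ and a smooth function $H$, defined near $\overline{W}$, such that:
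\begin{enumerate}
\item $H$ is $M$-admissible at every point of $W$,
\item $H(\zeta) \leq 0$,
\item $H \geq -A_0-3$ on $W$,
\item $H \geq 3$ on $\overline{W} \setminus W$.
\end{enumerate}
\end{proposition}

\begin{proof} We consider two cases.

\medskip
\noindent \textbf{Case 1:} $\zeta \in \Sigma'$. Let $O$, $w$, $h_0$ be given by Proposition~\ref{prop:flat}. Choose $R$ with $\norm{z} \leq R$ on $\overline{\Omega}$ and $\kappa>0$ with $2M\kappa R^2 < 1$. Let $h_1 = h_0 - \kappa\norm{z}^2$. If $y \in K^*$ and $v \in \Nc_y$ is non-zero, then Proposition~\ref{prop:flat} part (3) gives
\begin{align*}
\beta_\rho(v) - \Lc_{h_1}(v) = \kappa \norm{v}^2 > 2M\kappa^2R^2\norm{v}^2 \geq 2M\abs{\alpha_\rho(v) + \partial h_1(v)}^2.
\end{align*}
So $h_1$ is $2M$-admissible on $K^*$.

Let $\epsilon_0 = e^{-6} \min_{y \in K} \abs{\mu(\zeta,y)}$, and for $\tau \geq 0$ let
\begin{align*}
E_\tau = \{ y \in \partial \Omega : \abs{\ell(y)} \geq \epsilon_0 \text{ and } \abs{\Phi(y)} \leq \tau \}.
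\end{align*}
As $\tau \searrow 0$, these compact sets decrease to $E_0 \subset K^*$. On $E_0$ we have $h_0 = -\log\abs{c} \geq -A_0$ by Observation~\ref{obs:uniform}. At the points of $E_0$ where $\abs{\ell} = \epsilon_0$ we have $h_0 = \log(\abs{\mu}/\epsilon_0) \geq 6$. So we can fix $\tau > 0$ such that:
\begin{enumerate}
\item[(a)] $E_\tau \subset O$, and $h_1$ is $2M$-admissible on $E_\tau$,
\item[(b)] $h_0 > -A_0-1$ on $E_\tau$,
\item[(c)] $h_0 > 5$ on $E_\tau \cap \{\abs{\ell} = \epsilon_0\}$.
\end{enumerate}
Define
\begin{align*}
W = \{ y \in \partial \Omega : \abs{\ell(y)} > \epsilon_0 \text{ and } \abs{\Phi(y)} < \tau \}.
\end{align*}
Then $\overline{W} \subset E_\tau$. Also $\zeta \in W$, because $\abs{\ell(\zeta)} = \abs{\mu(\zeta,\zeta)} > \epsilon_0$.

By Proposition~\ref{prop:flat} part (1), $w$ maps $E_\tau$ into the closed sector $\Gamma = \{ \abs{\arg} \leq 2\pi/3\}$. The translate $1+\Gamma$ is contained in $\Gamma$ and has distance $\sqrt{3}/2$ from the origin. So for any $\sigma > 0$ the function
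\begin{align*}
V = \Real \sqrt{1+w/\sigma},
\end{align*}
defined with the principal branch, is positive and pluriharmonic near $E_\tau$. Further, $V(\zeta)=1$ and
\begin{align}\label{eq:V_lower}
V \geq \tfrac{1}{2}\abs{1+w/\sigma}^{1/2} \geq e^{-1} \quad \text{on } E_\tau.
\end{align}
Let
\begin{align*}
H = h_0 - \kappa\norm{z}^2 + \frac{1}{2M}\log V.
\end{align*}

Property (1) follows from (a) and Observation~\ref{obs:barrier}. Property (2) holds because $h_0(\zeta) = -\log\abs{c(\zeta)} = 0$. On $E_\tau$ we have $H \geq h_0 - 2$. So (b) gives (3), and (c) gives (4) at the points where $\abs{\ell}=\epsilon_0$. At the remaining points of $\overline{W} \setminus W$ we have $\abs{\Phi} = \tau$, and hence $\abs{w} \geq \tau/\max_{\partial \Omega}\abs{\ell}$. By the first inequality in Equation~\eqref{eq:V_lower}, (4) holds at these points once $\sigma$ is small enough.

\medskip
\noindent \textbf{Case 2:} $\zeta \notin \Sigma'$. Then $\zeta$ has finite type. Let $W_0$ be as in Theorem~\ref{thm:catlin}. Choose $\delta>0$ so small that $W = \{ y \in \partial \Omega : \norm{y-\zeta} < \delta\}$ has closure in $W_0$ and
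\begin{align*}
\frac{1}{4M\delta^2} > 2MB,
\end{align*}
where $B$ is the constant in Equation~\eqref{eq:B}. For $\Lambda \geq 4/\delta^2$, take $\lambda$ from Theorem~\ref{thm:catlin} and define
\begin{align*}
V = \norm{z-\zeta}^2 + \frac{2}{\Lambda}(2-\lambda) \quad \text{and} \quad H = \frac{1}{2M}\log \frac{V}{V(\zeta)}.
\end{align*}
On $\overline{W}$ we have $2/\Lambda \leq V \leq 2\delta^2$ and $\Lc_V(v) \leq -\norm{v}^2$. So by Equations~\eqref{eq:logV} and~\eqref{eq:B}, every non-zero null vector at a point of $W$ satisfies
\begin{align*}
\beta_\rho(v) - \Lc_H(v) > 2M\abs{\alpha_\rho(v)}^2 + 2M\abs{\partial H(v)}^2 \geq M\abs{\alpha_\rho(v) + \partial H(v)}^2.
\end{align*}
This is (1). Clearly $H(\zeta)=0$. Since $V(\zeta) \leq 4/\Lambda$, we have $V/V(\zeta) \geq 1/2$ on $W$, which gives (3). We also have $V/V(\zeta) \geq \Lambda\delta^2/4$ on $\overline{W}\setminus W$, which gives (4) once $\Lambda$ is large enough.
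\end{proof}

\section{Proof of Theorem~\ref{thm:weights}}\label{sec:global}

Fix an even smooth function $\vartheta \geq 0$ with support in $[-1/2,1/2]$ and integral one. The regularized minimum
\begin{align*}
m(t_1,\dots,t_k) = \int_{\Rb^k} \min_j (t_j+s_j) \prod_j \vartheta(s_j)\, ds
\end{align*}
is smooth, concave, and within $1/2$ of $\min_j t_j$. Its partial derivatives are non-negative and have sum one. If $t_j > 1+\min_i t_i$, then the variable $t_j$ can be omitted without changing the value.

\begin{lemma}\label{lem:min} If $H_1,\dots,H_k$ are $M$-admissible at $\xi$, then so is $h = m(H_1,\dots,H_k)$. \end{lemma}

\begin{proof} Let $p_1,\dots,p_k$ be the partial derivatives of $m$ at $(H_1(\xi),\dots,H_k(\xi))$. At $\xi$ we have $\partial h = \sum p_j \partial H_j$ and, by concavity, $\Lc_h(v) \leq \sum p_j \Lc_{H_j}(v)$. So for non-zero $v \in \Nc_\xi$,
\begin{equation*}
\beta_\rho(v) - \Lc_h(v) > M \sum_j p_j \abs{\alpha_\rho(v) + \partial H_j(v)}^2 \geq M \abs{\alpha_\rho(v) + \partial h(v)}^2. \qedhere
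\end{equation*}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:weights}] Fix $M \geq 1$. By Proposition~\ref{prop:local} part (2) and the compactness of $\partial\Omega$, there are finitely many pairs $(W_j,H_j)$ as in that proposition such that the open sets $\{y \in W_j : H_j(y) < 1\}$ cover $\partial \Omega$. For $y \in \partial \Omega$ define $h(y)$ to be the regularized minimum of the numbers $H_j(y)$, taken over those $j$ with $y \in W_j$.

The smallest of these numbers lies in $[-A_0-3,1)$. So $\abs{h} \leq A := A_0+4$.

Now fix $\xi \in \partial \Omega$. If $\xi \in \overline{W}_j \setminus W_j$, then $H_j > 2$ near $\xi$, so the index $j$ can be omitted at all points near $\xi$. Hence near $\xi$ the function $h$ is the regularized minimum of the fixed family $\{H_j : \xi \in W_j\}$. So $h$ is smooth, and it is $M$-admissible at $\xi$ by Lemma~\ref{lem:min}.
\end{proof}

\part{Regularity}

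\section{Proof of Theorems~\ref{thm:support} and~\ref{thm:main}}\label{sec:pf_support}

We will verify the hypothesis of Theorem~\ref{thm:straube}. In this section $C_1,C_2,\dots$ denote positive constants that do not depend on $M$.

Fix $M \geq 16$ and let $h$ be given by Theorem~\ref{thm:weights}. Extend $h$ to a smooth function on $\Cb^d$ with $\abs{h} \leq A+1$ and let $r = e^h\rho$. On $\partial \Omega$ we have $\norm{\nabla r} = e^h\norm{\nabla \rho}$, which is bounded above and below independently of $M$. Define
\begin{align*}
a(v) = \sum_{j,k} \frac{\partial^2 r}{\partial z_k \partial \bar{z}_j} \frac{\partial \rho}{\partial z_j}\, v_k.
\end{align*}
The integrand in Equation~\eqref{eq:straube} is $\abs{a(u^J)}^2$. For a null vector $v$,
\begin{align*}
a(v) = e^h \Big( \sum_j \abs{\partial \rho/\partial z_j}^2 \Big) \alpha_r(v), \quad \text{and so} \quad \abs{a(v)}^2 \leq C_1 \abs{\alpha_r(v)}^2.
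\end{align*}

First we modify $-h$ to obtain an estimate in all directions.

\begin{lemma}\label{lem:psi} There exist a smooth function $\psi$ with $\abs{\psi} \leq A+2$ on $\overline{\Omega}$ and a compact set $\Omega_0 \subset \Omega$ such that
\begin{align*}
\frac{M}{2C_1} \abs{a(v)}^2 \leq \Lc_\psi(v) - 2\abs{\partial \psi(v)}^2 + C_2\norm{v}^2
\end{align*}
at all points of $\overline{\Omega} \setminus \Omega_0$ and for all $v \in \Cb^d$.
\end{lemma}

\begin{proof} Let $v$ be a non-zero null vector. By admissibility and Equation~\eqref{eq:B},
\begin{align*}
-\Lc_h(v) > M\abs{\alpha_r(v)}^2 - B\norm{v}^2.
\end{align*}
Since $\partial h(v) = \alpha_r(v) - \alpha_\rho(v)$, we also have $4\abs{\partial h(v)}^2 \leq 8\abs{\alpha_r(v)}^2 + 8B\norm{v}^2$. As $M-8 \geq M/2$, the Hermitian form
\begin{align*}
F(v) = -\Lc_h(v) - 4\abs{\partial h(v)}^2 - \frac{M}{2C_1}\abs{a(v)}^2 + 9B\norm{v}^2
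\end{align*}
is positive on non-zero null vectors.

For $\xi \in \partial \Omega$ and $v \in \Cb^d$, let $v'$ be the orthogonal projection of $v$ to $\ker \partial \rho(\xi)$ and let
\begin{align*}
D(v) = \Lc_\rho(v') + \abs{\partial \rho(v)}^2.
\end{align*}
Then $D \geq 0$, and $D(v)=0$ only when $v$ is a null vector. By compactness of the set of unit vectors over $\partial\Omega$, there exists $s \geq 1$ such that $F + \frac{s}{32}D$ is positive definite at every point of $\partial \Omega$. Let
\begin{align*}
\psi = -h + \tfrac{1}{8} e^{s\rho}.
\end{align*}
Then $\abs{\psi} \leq A+2$ on $\overline{\Omega}$, and on $\partial \Omega$
\begin{align*}
\Lc_\psi(v) - 2\abs{\partial \psi(v)}^2 \geq -\Lc_h(v) - 4\abs{\partial h(v)}^2 + \frac{s}{8}\Lc_\rho(v) + \frac{s^2}{16}\abs{\partial \rho(v)}^2.
\end{align*}
Now $\Lc_\rho(v) \geq \Lc_\rho(v') - C_3\norm{v}\abs{\partial \rho(v)}$, and
\begin{align*}
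\frac{s}{8} C_3 \norm{v} \abs{\partial \rho(v)} \leq \frac{s^2}{32}\abs{\partial \rho(v)}^2 + \frac{C_3^2}{8}\norm{v}^2.
\end{align*}
Hence, with $C_2 = 9B + C_3^2/8$, on $\partial \Omega$ we have
\begin{align*}
\Lc_\psi(v) - 2\abs{\partial \psi(v)}^2 + C_2\norm{v}^2 - \frac{M}{2C_1}\abs{a(v)}^2 \geq F(v) + \frac{s}{32}D(v).
\end{align*}
So the left side is positive definite on $\partial \Omega$, and therefore in a neighborhood of $\partial \Omega$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:support}] Fix $1 \leq q \leq d$ and $u \in C^\infty_{(0,q)}(\overline{\Omega}) \cap \dom(\dbar^*)$. Write $\mathcal{Q}(u) = \|\dbar u\|_0^2 + \|\dbar^* u\|_0^2$.

Since $\Omega$ is pseudoconvex, the Morrey-Kohn-H\"ormander identity~\cite[Proposition 4.3.1]{CS2001} gives
\begin{align*}
\sideset{}{'}\sum_J \int_\Omega \Lc_\psi(u^J) e^{-\psi} \leq \int_\Omega \abs{\dbar u}^2 e^{-\psi} + \int_\Omega \abs{\dbar^*_\psi u}^2 e^{-\psi},
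\end{align*}
where the weighted adjoint has coefficients $(\dbar^*_\psi u)_J = (\dbar^* u)_J + \partial \psi(u^J)$. Since $\abs{\psi} \leq A+2$, it follows that
\begin{align*}
\sideset{}{'}\sum_J \int_\Omega \left( \Lc_\psi(u^J) - 2\abs{\partial \psi(u^J)}^2 \right) e^{-\psi} \leq 2e^{A+2} \mathcal{Q}(u).
\end{align*}
We combine this with Lemma~\ref{lem:psi} and the basic estimate $\norm{u}_0^2 \leq C_4 \mathcal{Q}(u)$. The result is
\begin{align*}
\sideset{}{'}\sum_J \int_\Omega \abs{a(u^J)}^2 \leq \frac{C_5}{M} \mathcal{Q}(u) + C(M) \int_{\Omega_0} \abs{u}^2,
\end{align*}
where $C(M)$ depends on $M$ but not on $u$.

Let $\chi \in C^\infty_c(\Omega)$ equal one on $\Omega_0$. By interior ellipticity, $\norm{\chi u}_1^2$ is bounded by a multiple of $\mathcal{Q}(u)$. Interpolating between $W^1$ and $W^{-1}$ gives
\begin{align*}
C(M) \int_{\Omega_0} \abs{u}^2 \leq \frac{1}{M} \mathcal{Q}(u) + C'(M) \norm{u}_{-1}^2.
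\end{align*}
So Equation~\eqref{eq:straube} holds with $\epsilon = (C_5+1)/M$. Since $M$ can be arbitrarily large, Theorem~\ref{thm:straube} applies for every $q$, and $\Omega$ is exactly regular.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}] A $\Cb$-convex domain is lineally convex, that is, each point of its complement lies on a complex hyperplane which misses the domain~\cite[Theorem 2.3.9]{APS2004}. In particular it is pseudoconvex. At a smooth boundary point the only possible such hyperplane is the complex tangent hyperplane. So
\begin{align}\label{eq:linear_support}
\Phi(\zeta,z) = \sum_j \frac{\partial \rho}{\partial z_j}(\zeta)(z_j - \zeta_j)
\end{align}
is a holomorphic support function on all of $\partial \Omega$, and Theorem~\ref{thm:support} applies.
\end{proof}

\section{Proof of Theorem~\ref{thm:DF}}\label{sec:pf_DF}

Fix $\eta \in (0,1)$. Apply Theorem~\ref{thm:weights} with $M \geq \max\{1,\eta/(1-\eta)\}$, extend $h$ smoothly to $\Cb^d$, and let $r = e^h\rho$. Then $\norm{\nabla r}$ is bounded above and below on $\partial \Omega$ independently of $\eta$, and
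\begin{align}\label{eq:DF_bd}
\theta_r(v) > \frac{1}{1-\eta}\abs{\alpha_r(v)}^2
\end{align}
for all non-zero null vectors $v$. The next lemma is one direction of the boundary characterization of the index in~\cite{L2019,AY2021}. We include a proof in our notation.

\begin{lemma} The function $f = -(-r)^\eta$ is strictly plurisubharmonic at all points of $\Omega$ close enough to $\partial \Omega$. \end{lemma}

\begin{proof} Suppose not. Then there are points $z_n \in \Omega$ converging to some $\xi \in \partial \Omega$ and non-zero vectors $X_n$ with $\Lc_f(X_n) \leq 0$ at $z_n$.

Near $\xi$, choose a frame $L_1,\dots,L_{d-1}$ of $\ker \partial r$ and a field $\nu$ with $\partial r(\nu) \equiv 1$. For $p \in \Cb^{d-1}$ let $L_p = \sum p_j L_j$. Put $\delta_n = -r(z_n)$. After scaling $X_n$ we can write
\begin{align*}
X_n = L_{p_n}(z_n) + \delta_n b_n \nu(z_n) \quad \text{with } \norm{p_n}^2 + \abs{b_n}^2 = 1.
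\end{align*}
Passing to a subsequence, we can assume $(p_n,b_n) \rightarrow (p,b)$. Dividing the inequality $\Lc_f(X_n) \leq 0$ by $\eta \delta_n^\eta$ gives, at $z_n$,
\begin{align}\label{eq:DF_n}
\frac{\Lc_r(L_{p_n})}{\delta_n} + 2\Real\left( \overline{b_n}\, \Lc_r(L_{p_n},\nu) \right) + \delta_n\abs{b_n}^2 \Lc_r(\nu) + (1-\eta)\abs{b_n}^2 \leq 0.
\end{align}
In particular the first term is bounded above. So $v = L_p(\xi)$ satisfies $\Lc_r(v) \leq 0$, and hence $v \in \Nc_\xi$.

Let $Y$ be a smooth real vector field near $\xi$ with $Yr \equiv 1$. Its flow for time $\delta_n$ takes $z_n$ to a point of $\partial \Omega$, where $\Lc_r(L_{p_n}) \geq 0$. Also, $Y\Lc_r(L_p) = -\theta_r(v)$ at $\xi$ by Equation~\eqref{eq:theta}. So by the mean value theorem, the first term in Equation~\eqref{eq:DF_n} is at least $\theta_r(v) + o(1)$. Letting $n \rightarrow \infty$ gives
\begin{align*}
\theta_r(v) + 2\Real\left( \bar{b}\, \alpha_r(v) \right) + (1-\eta)\abs{b}^2 \leq 0.
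\end{align*}
If $v=0$, then $\abs{b}=1$ and this is false. If $v \neq 0$, then the left side is at least $\theta_r(v) - \abs{\alpha_r(v)}^2/(1-\eta)$, which is positive by Equation~\eqref{eq:DF_bd}. In both cases we have a contradiction.
\end{proof}

Choose $\delta>0$ so that $f$ is strictly plurisubharmonic on $\{-3\delta < f < 0\}$, and $\kappa > 0$ so that $\kappa\norm{z}^2 < \delta$ on $\overline{\Omega}$. Let $\tilde{f}$ be a regularized maximum of $f$ and $\kappa\norm{z}^2 - 2\delta$, with a small regularization parameter. Then $\tilde{f} = f$ near $\partial \Omega$, and $\tilde{f} = \kappa\norm{z}^2-2\delta$ near $\{f \leq -3\delta\}$. So $\tilde{f}$ is smooth, negative, and strictly plurisubharmonic on $\Omega$. The function $-(-\tilde{f})^{1/\eta}$ agrees with $r$ near $\partial \Omega$, and so it is a defining function with all the required properties. This proves Theorem~\ref{thm:DF}.

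\part{Examples}

\section{Examples}\label{sec:examples}

\subsection{Preimages of $\Cb$-convex domains} Suppose $D \subset \Cb^k$ is a smoothly bounded $\Cb$-convex domain with defining function $\rho_D$, and let $\Phi_D$ be the function in Equation~\eqref{eq:linear_support} for $D$. Suppose $F : U \rightarrow \Cb^k$ is holomorphic on an open set $U \subset \Cb^d$, and $\Omega = F^{-1}(D)$ is a relatively compact domain in $U$ with $d(\rho_D \circ F) \neq 0$ on $\partial \Omega$. Then $\Omega$ is pseudoconvex, and
\begin{align*}
\Phi(\zeta,z) = \Phi_D(F(\zeta),F(z))
\end{align*}
is a holomorphic support function on $\partial \Omega$. Indeed, at a zero $y \in \partial \Omega$ its differential is a non-zero multiple of $\partial(\rho_D \circ F)(y)$. So $\Omega$ is exactly regular and has Diederich-Forn{\ae}ss index one. These domains need not be simply connected.

\subsection{Example~\ref{ex:worm}}\label{sec:worm} Fix $a>0$. Let $\phi : \Rb \rightarrow [0,\infty)$ be a smooth even convex function which vanishes on $[-a,a]$ and satisfies $\phi(a+\sigma) = e^{-1/\sigma}$ for small $\sigma>0$. The worm domain
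\begin{align*}
\Wc = \left\{ (z,w) \in (\Cb \setminus \{0\}) \times \Cb : \abs{w - e^{i\log\abs{z}^2}}^2 < 1 - \phi\left(\log\abs{z}^2\right) \right\}
\end{align*}
is smoothly bounded and pseudoconvex. It is strongly pseudoconvex away from the annulus $\{w=0,\ |\log\abs{z}^2| \leq a\}$~\cite{DF1977b}, and it is not globally regular~\cite{Ch1996}. At strongly pseudoconvex points, property (1) of Example~\ref{ex:worm} is Narasimhan's lemma. So it is enough to consider a point $(z_0,0)$ of the annulus.

Near $z_0$ write $2\log z = x+iy$, and let $u = we^{-i(x+iy)}$. Multiplying the defining function of $\Wc$ by $e^y$ gives
\begin{align*}
-2\Real u + \abs{u}^2 e^{-y} + \phi(x)e^y.
\end{align*}
As a coordinate near $z_0$ we use $\omega = z-z_0$ if $\abs{z_0} \geq 1$, and $\omega = 1/z - 1/z_0$ otherwise. Since $e^{-y}$ has positive Laplacian, there is a holomorphic polynomial $g(\omega)$ such that
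\begin{align*}
G := e^{-y} - 2\Real g = 1 + c_0\abs{\omega}^2 + O(\abs{\omega}^3), \quad \text{with } c_0 > 0.
\end{align*}
Substitute $u = v/(1+vg)$ and multiply by $\abs{1+vg}^2$. In the coordinates $(\omega,v)$ the defining function becomes
\begin{align*}
r = -2\Real v + \abs{v}^2 G + \phi(x)E, \quad \text{where } E = e^y\abs{1+vg}^2 > 0.
\end{align*}
We claim that $r$ is convex near the origin. Below, $\Hess$ is the real Hessian in these coordinates, and $c,C$ are positive constants which may change from line to line.

Since $dG = O(\abs{\omega})$ and $\Hess G \geq c\abs{d\omega}^2$, near the origin we have
\begin{align}\label{eq:hess1}
\Hess\left( \abs{v}^2G \right) = 2G\abs{dv}^2 + 4\Real(\bar{v}\,dv)\,dG + \abs{v}^2 \Hess G \geq \abs{dv}^2.
\end{align}
If $z_0$ is in the interior of the annulus, then $\phi(x)$ vanishes near $z_0$ and the claim follows.

Otherwise let $\sigma = \abs{x}-a$. By the choice of $\omega$, we have $\sigma = \log\abs{\omega+\omega_0}^2 - a$ for some $\omega_0 \neq 0$. The Hessian of this function is positive in the direction tangent to its level circles. So $\Hess \sigma \geq c\abs{d\omega}^2 - C\,d\sigma^2$ near the origin. Where $\sigma \leq 0$, the Hessian of $\phi(x)E$ vanishes. Where $\sigma>0$ is small, put $f = e^{-1/\sigma}$. Then
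\begin{align*}
\Hess(fE) &= f\left( E\,\frac{1-2\sigma}{\sigma^4}\,d\sigma^2 + \frac{E}{\sigma^2}\Hess \sigma + \frac{2}{\sigma^2}\,d\sigma\,dE + \Hess E \right) \\
& \geq f\left( \frac{c}{\sigma^4}\,d\sigma^2 + \frac{c}{\sigma^2}\abs{d\omega}^2 - C\abs{d\omega}^2 - C\abs{dv}^2 \right) \geq -Cf\abs{dv}^2.
\end{align*}
Adding Equation~\eqref{eq:hess1} gives $\Hess r \geq (1-Cf)\abs{dv}^2 \geq 0$ near the origin. This proves the claim and completes Example~\ref{ex:worm}.

\begin{remark} So $\Wc$ has local holomorphic support functions near every boundary point. By Theorem~\ref{thm:support}, it has no holomorphic support function in the sense of Definition~\ref{defn:support} on any neighborhood of the annulus.
\end{remark}

\end{document}
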